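\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Fb}{\overline{F}{}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\w}{\mathfrak{w}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Mixed Hodge structures and Eisenstein residues]
{Mixed Hodge structures and residues of Eisenstein series}
\author{Claude}
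\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the weight graded quotients of the cohomology of a noncompact
locally symmetric variety are glued together over $\R$.
We express extension classes as residues of Eisenstein series,
which determines the real mixed Hodge structure completely in $\Q$-rank one.
In arbitrary $\Q$-rank, we prove that the mixed Hodge structure splits over $\R$
if and only if the cone attached to every cusp is a Lorentz cone of odd dimension.
For orthogonal modular varieties of even dimension,
the imaginary part of the periods of the Eisenstein series of canonical weight
is given by the hyperbolic volume of the cusp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The cohomology of a noncompact locally symmetric variety has two descriptions
of quite different nature, one by mixed Hodge theory and the other by Eisenstein series.
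Most of what is known about their relation concerns the weight graded quotients.
The subject of this paper is the way these quotients are glued together.
We relate the gluing over $\R$ to the poles of Eisenstein series,
and use this to decide, for every irreducible locally symmetric variety,
whether its real mixed Hodge structure is split.

Let $\mathbb{G}$ be a connected $\Q$-simple group of positive $\Q$-rank such that
the symmetric space $\D$ of $G=\mathbb{G}(\R)^{\circ}$ is Hermitian.
Let $\G<G$ be an arithmetic subgroup, which will be neat until \S \ref{sec: non-neat},
and put $X=\G\backslash\D$, $n=\dim X$.
The cohomology $H^k(X)$ has weights $\geq k$,
and $W_kH^k(X)$ is spanned by the classes of square-integrable harmonic forms.
Ma \cite{Ma} described the weight filtration on $F^nH^n(X)$ by the Siegel operators,
and pointed out that the relation between the higher weights and the continuous spectrum
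is not understood in general.

To each cusp $F$ of $\D$ is attached a homogeneous cone $C(F)$ in a vector group $U(F)$,
and $\D$ is a family of tube domains $\{x+iy \mid x\in U(F),\ y\in C(F)\}$.
Differential forms invariant under $U(F)$ have a second bigrading besides the usual one,
the \textit{limit type}, in which $dx$ has type $(1,1)$ and $dy$ has type $(0,0)$.
Let $h$ and $N$ be the contraction and the Lie derivative
for the vector field $\sum y_j\,\partial/\partial x_j$, and put
\begin{equation*}
\alpha_{\pm}=e^{\pm iN}\alpha, \qquad B\alpha=\int_{-i}^{i}he^{sN}\alpha\,ds .
\end{equation*}
Let $E(\alpha,s)$ be the Eisenstein series obtained by summing $t^s\alpha$,
where $t$ is the height function at $F$.
Our basic formula is the following (Theorem \ref{thm: residue} and Theorem \ref{thm: rank one}).

\begin{theorem}\label{thm: intro residue}
Let $\alpha$ be a closed $k$-form of limit type $(a,b)$ with $a+b\geq k+2$,
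whose coefficients are induced from cusp forms or from the constants
on the Levi subgroup at $F$, as in \S \ref{ssec: Eisenstein}.
Then $E(\alpha_{\pm},s)$ are holomorphic at $s=0$.
Their values define classes $[E_+]\in F^aH^k(X)$ and $[E_-]\in\Fb^bH^k(X)$, and
\begin{equation*}
[E_+]-[E_-]=-\big[\,{\rm Res}_{s=0}\,E(d\log t\wedge B\alpha,\,s)\,\big]\ \in W_kH^k(X).
\end{equation*}
When $\mathbb{G}$ has $\Q$-rank one, these residues give all the extension classes
of the real mixed Hodge structure on $H^k(X)$.
\end{theorem}

When $a+b=k+1$, the residue of $E(d\log t\wedge\alpha,s)$ obstructs the closedness of $E_{\pm}$.
Thus the poles which prevent a boundary class of weight $k+1$ from lifting to $X$
act in higher weights by making the lifts mixed.

We say that a mixed Hodge structure \textit{splits over $\R$}
if it is a direct sum of pure real Hodge structures.
For $H^{\ast}(X)$ this is the real form of the Manin--Drinfeld principle.
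The \textit{Lorentz cone} of dimension $m\geq1$ is
$\{y_1>(y_2^2+\cdots+y_m^2)^{1/2}\}$; for $m=1$ it is the half-line.
Our main result holds in arbitrary $\Q$-rank
(Theorem \ref{thm: nonsplit} and Theorem \ref{thm: split}).

\begin{theorem}\label{thm: intro main}
The mixed Hodge structure on $H^{\ast}(X)$ splits over $\R$ if and only if
$C(F)$ is a Lorentz cone of odd dimension for every cusp $F$.
\end{theorem}

In particular, the answer does not depend on $\G$.
The condition holds in exactly three cases:
\begin{enumerate}
\item[(A)] every $C(F)$ is a half-line, as for Picard modular varieties;
\item[(B)] $\mathbb{G}$ is isogenous to ${\rm SO}(2,n)$ with $n\geq3$ odd;
\item[(C)] $\mathbb{G}$ is isogenous to a non-split $\Q$-form of ${\rm Sp}(6,\R)$.
\end{enumerate}
Case (B) contains the Siegel modular $3$-folds and the period spaces of polarized $K3$ surfaces.

Outside these cases, we apply Theorem \ref{thm: intro residue}
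at the point where the residues are constant,
and detect the resulting invariant form by a Chern--Simons transgression on the cone.
In case (B), the proof uses Franke's filtration
together with the Vogan--Zuckerman classification.
The simplest non-split extension has a closed expression (\S \ref{ssec: orthogonal}).

\begin{corollary}\label{cor: intro}
Let $X$ be an orthogonal modular variety of even dimension $n\geq4$
and $F$ be a $0$-dimensional cusp,
with associated hyperbolic manifold $\G_F\backslash\mathbb{H}^{n-1}$.
Let $E$ be the holomorphic Eisenstein series of canonical weight at $F$,
normalized by a basis of $U(F)\cap\G$. Then
\begin{equation*}
{\rm Im}\,[E]=\pm\,\frac{n+2}{2\chi(X)}\cdot
\frac{\vol(\G_F\backslash\mathbb{H}^{n-1})}{\vol(S^{n-1})}\cdot[e]\ \neq0
\qquad\text{in } H^n(X,\R),
\end{equation*}
where $e$ is the Euler form of the standard orthogonal bundle of rank $n$.
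\end{corollary}

The idea of finding extensions in Eisenstein cohomology,
and of computing them by comparing a holomorphic and an antiholomorphic representative,
is due to Harder \cite{Ha3}.
Non-split extensions were found for Hilbert modular surfaces by Caspar \cite{Cas},
and for Hilbert modular varieties by Davidescu--Scholl \cite{DS} and Silliman \cite{Si}.
Hain \cite{Hai} found an extension in $H^6(\mathcal{A}_3)$.
Looijenga \cite{Lo2} proved its non-splitting by relating the Chern classes of
Goresky--Pardon \cite{GP} on the Satake compactification to regulators;
see also \cite{BCGP}, \cite{A45} for other $\mathcal{A}_g$.
The use of Chern classes in \S \ref{sec: nonsplit} follows the lead of these works.

The graded quotients were studied by
Oda--Schwermer \cite{OS}, Harris--Zucker \cite{HZ2}, \cite{HZ3} and Ma \cite{Ma}.
Nair \cite{Na} related weighted cohomology and Franke's theory to mixed Hodge modules
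(see also Ni \cite{Ni}); we do not use his results.
We should mention what is not done here.
We treat only constant coefficients, and we say nothing about splitting over $\Q$ in cases (A)--(C).
In $\Q$-rank $\geq2$ we decide splitting, but do not compute every extension class.

The plan of the paper is as follows.
\S \ref{sec: MHS} collects facts from mixed Hodge theory,
and \S \ref{sec: shear} introduces the operators $N$ and $B$.
Theorem \ref{thm: intro residue} is proved in \S \ref{sec: extension}.
The two directions of Theorem \ref{thm: intro main} are proved in
\S \ref{sec: nonsplit} and \S \ref{sec: split}.
In \S \ref{sec: non-neat} we remove the neatness assumption from Theorem \ref{thm: intro main},
and in \S \ref{sec: example} we work out the classical cases.

\section{Mixed Hodge theory}\label{sec: MHS}

In this section we recall what we need on real mixed Hodge structures
and on the Hodge filtration of $X$. From now on ``split'' means split over $\R$.

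\subsection{Real splittings}\label{ssec: splitting}

A real mixed Hodge structure with only two adjacent weights is split,
and subquotients of split structures are split.
If $H=\bigoplus H^{p,q}$ is split, then
\begin{equation}\label{eqn: split sum}
F^aH+\Fb^bH=\bigoplus_{p\geq a\ \text{or}\ q\geq b}H^{p,q}.
\end{equation}

Let $0\to H'\to H\to H''\to0$ be an extension with $H'$ pure of weight $k$
and $H''$ split of weights $>k$.
An element $x\in H''$ of type $(a,b)$ has lifts $x_+\in F^aH$ and $x_-\in\Fb^bH$. The maps
\begin{equation}\label{eqn: extension class}
x\ \mapsto\ x_+-x_-\in H'/(F^aH'+\Fb^bH')
\end{equation}
determine the extension up to isomorphism (\cite{Car}).
We call them its \textit{extension class}.

\begin{lemma}\label{lem: criterion}
Let $H$ have weights $\geq k$, and suppose that only types $(u,u)$ occur in weights $\geq k+2$.
If $H=W_{2u-1}+F^u\cap\Fb^u$ whenever $2u\geq k+2$, then $H$ is split.
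\end{lemma}

\begin{proof}
We may assume that the top weight is $2u\geq k+2$.
Since $F^u\cap\Fb^u\cap W_{2u-1}=0$, the space $F^u\cap\Fb^u$
is a real Hodge substructure complementary to $W_{2u-1}$.
The hypothesis passes to the direct summand $W_{2u-1}$, and we conclude by induction.
\end{proof}

\subsection{Automorphic differential forms}\label{ssec: forms}

Fix $o\in\D$ with stabilizer $K$, and write $\g=\mathfrak{k}\oplus\mathfrak{p}$.
For a $(\g,K)$-module $\Pi$ we put $\Omega^k(\Pi)={\rm Hom}_K(\wedge^k\mathfrak{p},\Pi)$
and denote the cohomology of this complex by $H^k(\Pi)$.
If $\Pi$ consists of functions on $G$,
then $\Omega^k(\Pi)$ is the space of $k$-forms on $\D$ with coefficients in $\Pi$.
We write $F^a$ also for the space of forms all of whose components
have type $(p,q)$ with $p\geq a$.

The forms on $X$ all of whose invariant derivatives have moderate growth
give Dolbeault resolutions of the sheaves of logarithmic forms on a toroidal compactification
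(\cite{Hr}, \cite[\S\S 2--3]{Su}).
Hence \textit{a closed automorphic form in $F^a$ has its class in $F^aH^k(X)$}.
We use this without further mention.
We write $H^k_{(2)}$ for the space of square-integrable harmonic $k$-forms.
Its image in $H^k(X)$ is $W_kH^k(X)$ (\cite{Lo1}, \cite{SS}, \cite[\S 5]{HZ3}).

\section{Siegel domain realization}\label{sec: shear}

In this section we compare the two bigradings on differential forms at a cusp.

\subsection{Notation}\label{ssec: notation}

We follow \cite[\S III.4]{AMRT}.
Let $F$ be a cusp, $P(F)<G$ its stabilizer, $W(F)$ the unipotent radical of $P(F)$
with Lie algebra $\w$, and $U(F)$ the center of $W(F)$. We put $\G(F)=\G\cap P(F)$.
The domain $\D$ is an open set in a principal $U(F)_{\C}$-bundle $\D(F)\to\mathcal{V}_F$.
There is a $P(F)$-equivariant map $y\colon\D(F)\to U(F)$ with
$y(z\cdot p)=y(p)+{\rm Im}\,z$ for $z\in U(F)_{\C}$, and $\D=y^{-1}(C(F))$.

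Let $L=AM$ be the Levi subgroup of $P(F)$ stable under the Cartan involution at $o$,
where $A\simeq\R_{>0}$. Its orbit
\begin{equation*}
S=L\cdot o\simeq C(F)\times F
\end{equation*}
is totally geodesic, and $\D\simeq W(F)\times S$.
Likewise $\mathcal{V}_F\simeq(W(F)/U(F))\times F$,
where the slices $\{v\}\times F$ are complex submanifolds.
The orbit $U(F)\cdot S$ is a totally geodesic complex submanifold $T\times F$,
where $T=U(F)+iC(F)$.

Let $a^{2\rho}$ be the determinant of $a\in A$ on $\w$. We put
\begin{equation*}
t(wam\cdot o)=a^{2\rho},\qquad \lambda=d\log t .
\end{equation*}
The function $t$ is $\G(F)$-invariant and depends only on $y$.
The form $\lambda$ is $P(F)$-invariant.

\subsection{Limit types}\label{ssec: limit type}

Define a real $U(F)$-valued $1$-form $\theta$ on $\D$ by $\theta+i\,dy=2i\,\partial y$.
It is a connection form for the action of $U(F)$, equal to $dx$ on $T\times F$,
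and $d\theta$ is the pullback of a $(1,1)$-form on $\mathcal{V}_F$.
Over the invariant functions, the algebra of $U(F)$-invariant forms is freely generated by
the components of $\theta$ and $dy$ and the forms pulled back from $\mathcal{V}_F$.
We define the \textit{limit type} by giving $\theta$ type $(1,1)$, $dy$ type $(0,0)$,
and forms on $\mathcal{V}_F$ their Hodge type.
Let $F^a_{\infty}$ be the span of the limit types $(a',b')$ with $a'\geq a$.

Let $\xi$ be the vector field whose value at $p\in\D$ is generated by $y(p)\in U(F)$.
It is $P(F)$-invariant. On $U(F)$-invariant forms, let
$h$ be the contraction with $\xi$ and $N=dh+hd$.

\begin{lemma}\label{lem: shear}
The operator $N$ is a nilpotent derivation, linear over the invariant functions
and commuting with $d$ and $h$.
The automorphism $e^{iN}$ maps $F^a_{\infty}$ onto the space of invariant forms in $F^a$.
The operator $B=\int_{-i}^{i}he^{sN}ds$ satisfies
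\begin{equation}\label{eqn: homotopy}
dB+Bd=e^{iN}-e^{-iN}.
\end{equation}
\end{lemma}

\begin{proof}
We have $h\theta=y$, while $h$ kills $dy$ and the forms from $\mathcal{V}_F$.
Hence $N\theta=dy$, and $N$ kills the other generators and the invariant functions.
So $e^{iN}$ is the algebra automorphism which sends $\theta$ to $\theta+i\,dy$
and fixes the other generators.
The components of $\theta+i\,dy$ and the $(1,0)$-forms on $\mathcal{V}_F$
span the $(1,0)$-forms on $\D$, which gives the second assertion.
Finally $dB+Bd=\int_{-i}^iNe^{sN}ds$.
\end{proof}

This is a version, on differential forms, of the familiar relation
between a nilpotent orbit and its limit Hodge filtration (cf.~\cite{HZ2}).

\section{Extension classes}\label{sec: extension}

In this section we prove Theorem \ref{thm: intro residue}.

\subsection{Eisenstein series}\label{ssec: Eisenstein}

Let $\G_M$ be the image of $\G(F)$ in $M$,
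let $\mathcal{U}$ be a module of finite length of automorphic forms on $\G_M\backslash M$,
and let $\nu$ be a positive real multiple of $\rho$.
Let $I=I(\mathcal{U},\nu)$ be the space of $K$-finite functions $f$ on $G$ with
$f(wamk)=a^{\rho+\nu}f(mk)$ and with $m\mapsto f(mk)$ in $\mathcal{U}$ for all $k\in K$.
We assume that the Casimir operator kills $I$, and that either
\begin{equation}\label{eqn: data}
\mathcal{U}\ \text{is cuspidal},\qquad\text{or}\qquad \mathcal{U}=\C\ \text{and}\ \nu=\rho .
\end{equation}
For $\varphi\in\Omega^k(I)$ we consider the Eisenstein series
\begin{equation*}
E(\varphi,s)=\sum_{\gamma\in\G(F)\backslash\G}\gamma^{\ast}(t^s\varphi).
\end{equation*}
It continues meromorphically, with at most a simple pole at $s=0$:
\begin{equation*}
E(\varphi,s)=s^{-1}R(\varphi)+E_0(\varphi)+O(s).
\end{equation*}
Here $E_0(\varphi)$ is automorphic, and $R$ is induced by a $(\g,K)$-homomorphism
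from $I$ to the square-integrable automorphic forms (\cite{La2}, \cite[IV.3.11]{MW}).
In the second case of \eqref{eqn: data}, the image of this homomorphism
is the space of constants, and the function $t$ has nonzero image (cf.~\cite{La1}).

The operators $R$ and $E_0$ preserve Hodge types.
By Kuga's lemma $R(\varphi)$ is harmonic, and so closed.
Comparing coefficients in $dE(\varphi,s)=E(d\varphi,s)+sE(\lambda\wedge\varphi,s)$, we get
\begin{equation}\label{eqn: d Eisenstein}
R(d\varphi)=0,\qquad dE_0(\varphi)=E_0(d\varphi)+R(\lambda\wedge\varphi).
\end{equation}
The operators $h$, $N$ and $\lambda\wedge$ are given by $P(F)$-invariant tensor fields.
Their matrix coefficients are $K$-finite functions on $P(F)\backslash G$,
so they preserve $\Omega^{\bullet}(I)$.

\begin{theorem}\label{thm: residue}
Let $\alpha\in\Omega^k(I)$ be closed and of limit type $(a,b)$ with $a+b>k$.
Put $\alpha_{\pm}=e^{\pm iN}\alpha$.

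(1) The series $E(\alpha_{\pm},s)$ are holomorphic at $s=0$.
Their values satisfy $E_+\in F^a$, $E_-\in\Fb^b$ and $dE_{\pm}=R(\lambda\wedge\alpha)$.

(2) If $a+b\geq k+2$, then $E_{\pm}$ are closed, and in $H^k(X)$ we have
\begin{equation}\label{eqn: residue formula}
[E_+]-[E_-]=-[R(\lambda\wedge B\alpha)].
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem: shear} we have $\alpha_+\in F^a$ and $\alpha_-\in\Fb^b$.
Moreover $\alpha_{\pm}-\alpha=d\int_0^{\pm i}he^{sN}\alpha\,ds$
is exact in $\Omega^{\bullet}(I)$, and so is its product with $\lambda$.
By \eqref{eqn: d Eisenstein} it follows that
\begin{equation*}
R(\alpha_{\pm})=R(\alpha),\qquad R(\lambda\wedge\alpha_{\pm})=R(\lambda\wedge\alpha).
\end{equation*}
Hence $R(\alpha)$ and $R(\lambda\wedge\alpha)$ lie in $F^a\cap\Fb^b$.
A form of degree $<a+b$ in $F^a\cap\Fb^b$ is zero.
So $R(\alpha_{\pm})=0$, and (1) follows from \eqref{eqn: d Eisenstein}.
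If $a+b\geq k+2$, we also have $R(\lambda\wedge\alpha)=0$.
Then \eqref{eqn: homotopy} and \eqref{eqn: d Eisenstein} give
$dE_0(B\alpha)=E_+-E_-+R(\lambda\wedge B\alpha)$.
\end{proof}

\subsection{The case of $\Q$-rank one}\label{ssec: rank one}

Assume that $\mathbb{G}$ has $\Q$-rank one.
Then $\G_M\backslash M$ is compact, so every $\mathcal{U}$ is cuspidal.
The boundary $\partial X$ is homotopy equivalent to $\bigsqcup_F\G(F)\backslash\D$,
where $F$ runs over the cusps modulo $\G$. We use the following known facts.

\begin{enumerate}
\item (\cite{Ha2})
$H^k(\partial X)$ is represented isomorphically by the space $\HH^k$ of harmonic forms on the
manifolds $\G_M\backslash M/(K\cap M)$ with values in Kostant's harmonic subspace of
$\wedge^{\bullet}\w^{\ast}$, regarded as $W(F)$-invariant forms on $\D$.
This is a direct sum of spaces of closed forms with coefficients in
modules $I(\mathcal{U},\nu)$ killed by the Casimir operator, where now $\nu$ may have either sign.
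\item (\cite[\S 5]{HZ2}, \cite{BW})
The mixed Hodge structure on $H^k(\partial X)$ is split,
and its bigrading is the bigrading of $\HH^k$ by limit types.
\item (\cite{Lo1}, \cite{SS}, \cite{LR})
The exponent $\nu=0$ does not occur.
The part $\HH^k_+$ with $\nu>0$ is the part of weights $>k$, and there is an exact sequence
\begin{equation*}
\HH^{k-1}_+\to H^k_{(2)}\to H^k(X)\to\HH^k_+\to H^{k+1}_{(2)}.
\end{equation*}
The last map sends $\alpha$ to the $L^2$-class of $d(\chi\alpha)$,
where $\chi$ is a cutoff function equal to $1$ near the cusp.
\end{enumerate}

Let $\HH^k_m$ be the part of $\HH^k$ of limit types $(a,b)$ with $a+b=k+m$, and put
\begin{equation*}
r\colon\HH^k_1\to H^{k+1}_{(2)},\qquad r(\alpha)=R(\lambda\wedge\alpha).
\end{equation*}

\begin{theorem}\label{thm: rank one}
The graded quotients of $H^k(X)$ are
\begin{equation*}
W_k=H^k_{(2)}/r(\HH^{k-1}_1),\qquad \Gr^W_{k+1}={\rm Ker}(r|_{\HH^k_1}),\qquad
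\Gr^W_{k+m}=\HH^k_m\quad(m\geq2).
\end{equation*}
As a real mixed Hodge structure, $H^k(X)$ is the direct sum of $\Gr^W_{k+1}$ and
the extension of $\bigoplus_{m\geq2}\HH^k_m$ by $W_k$ whose class is
$\alpha\mapsto-[R(\lambda\wedge B\alpha)]$.
\end{theorem}

\begin{proof}
Let $\alpha\in\HH^k_+$ have exponent $\nu$ and limit type $(a,b)$.
Apart from $\alpha_{\pm}$ itself, the constant terms of $E_{\pm}$ have exponent $-\nu$.
Hence $E_{\pm}-\chi\alpha_{\pm}$ is square-integrable.
Since $\alpha_{\pm}$ is cohomologous to $\alpha$,
the last map in (3) sends $\alpha$ to $dE_{\pm}=R(\lambda\wedge\alpha)$.
This vanishes if $a+b\geq k+2$, which gives the graded quotients.

The quotient $H^k(X)/W_k$ is split by (2),
and the extension of $\Gr^W_{k+1}$ by $W_k$ is trivial.
When $a+b\geq k+2$, the classes $[E_+]\in F^a$ and $[E_-]\in\Fb^b$ are lifts of $\alpha$.
So \eqref{eqn: extension class} is given by \eqref{eqn: residue formula}.
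\end{proof}

\section{Non-splitting}\label{sec: nonsplit}

We return to arbitrary $\Q$-rank. This section is devoted to the following.

\begin{theorem}\label{thm: nonsplit}
If some $C(F)$ is not a Lorentz cone of odd dimension, then $H^{\ast}(X)$ is not split.
\end{theorem}

In \S \ref{ssec: criterion} we reduce this to a question about invariant forms on $\D$.
The question is answered in \S \ref{ssec: transgression} and \S \ref{ssec: proof nonsplit}.

\subsection{A criterion}\label{ssec: criterion}

Let $\TT$ be the algebra of $G$-invariant forms on $\D$.
It is the cohomology ring of the compact dual.
Its elements have type $(p,p)$ and are polynomials in Chern forms of automorphic vector bundles.
For a cusp $F$ and $\eta\in\TT$, we write $\eta|_F$ for the restriction of $\eta$
to the factor $F$ of $S$, and also for its pullback to $S$. We put
\begin{equation*}
\Psi_F(\eta)=(B\eta)|_S.
\end{equation*}
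This is an $L$-invariant form on $S$ which depends only on $\eta|_{T\times F}$.

\begin{lemma}\label{lem: derivation}
We have $\Psi_F(\eta\wedge\eta')=\Psi_F(\eta)\wedge\eta'|_F+\eta|_F\wedge\Psi_F(\eta')$.
\end{lemma}

\begin{proof}
It suffices to show that $(e^{sN}\eta)|_S=\eta|_F$ for all $s$.
The derivative of the left side in $s$ is $d(he^{sN}\eta)|_S$.
This is zero because invariant forms on the symmetric space $S$ are closed.
At $s=i$, the operation substitutes $2i\,dy$ for $dz$ and $0$ for $d\bar z$ on $T$.
Now $\eta|_{T\times F}$ is a sum of products of invariant forms on $T$ and on $F$,
and those on $T$ have type $(p,p)$. So only $\eta|_F$ survives.
\end{proof}

The next lemma is a part of Franke's description of the invariant forms
in the cohomology \cite{Fr2}. We include a geometric proof.

\begin{lemma}\label{lem: compact support}
Let $\tau,\eta\in\TT$ have complementary degrees, with $\tau\wedge\eta\neq0$.
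If $\eta|_F=0$ for every cusp $F$, then $[\tau]\neq0$ in $H^{\ast}(X)$.
\end{lemma}

\begin{proof}
Let $X^{\Sigma}$ be a smooth projective toroidal compactification
whose boundary components $D_i$ are smooth (\cite[Appendix A]{Ma}).
By Mumford \cite{Mu}, regarding invariant forms as currents gives a ring homomorphism
$\TT\to H^{\ast}(X^{\Sigma})$, $\eta\mapsto\bar\eta$,
which sends Chern forms to the Chern classes of the canonical extensions.
In particular $\bar\tau\bar\eta\neq0$.

By Goresky--Pardon \cite{GP}, these Chern classes are pulled back from classes on the
Baily--Borel compactification. By their construction, the latter restrict on the closure of a
stratum $X_F$ to the corresponding classes of the induced bundles on $X_F$.
So $\bar\eta$ is the pullback of a class whose pullback to
a toroidal compactification of $X_F$ is the class of $\eta|_F=0$.
Each $D_i$ maps onto the closure of some $X_F$,
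and after a modification of $D_i$ this map factors through that toroidal compactification.
Hence $\bar\eta|_{D_i}=0$ for all $i$.

If $[\tau]=0$ on $X$, then $\bar\tau$ is a sum of Gysin images from the $D_i$ (\cite{De}).
The projection formula then gives $\bar\tau\bar\eta=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop: criterion}
Suppose that a homogeneous $\eta\in\TT$ restricts to zero on all cusps,
and that $\lambda\wedge\Psi_F(\eta)\neq0$ for one cusp $F$.
Then $H^k(X)$ is not split for $k=2n-\deg\eta$.
\end{proposition}

\begin{proof}
We decompose $\Psi_F(\eta)$ according to the degree along $C(F)$,
and take a component $\psi$ with $\lambda\wedge\psi\neq0$.
By invariance $\psi$ has type $(j,j)$ along $F$, so its degree $l$ along $C(F)$ is odd.
Let $\gamma$ be the Hodge star on $S$ of the complex conjugate of $\lambda\wedge\psi$,
and let $\vol_W$ be an invariant volume form on $W(F)$. On $\D=W(F)\times S$ we put
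\begin{equation*}
\alpha=\vol_W\wedge\gamma .
\end{equation*}
This is a closed $k$-form.
It is invariant under $W(F)M$, because $M$ changes $\vol_W$
and the orientation of $S$ by the same sign.
It is multiplied by $a^{2\rho}$ under $A$. Thus $\alpha\in\Omega^k(I(\C,\rho))$.

The form $\vol_W$ is the product of all components of $\theta$ with a form on $\mathcal{V}_F$,
which has type $(d,d)$ since the slices $\{v\}\times F$ are complex.
The form $\gamma$ has degree $\dim U(F)-l-1$ in $dy$.
Hence $\alpha$ has limit type $(a,a)$ with $2a=k+l+1\geq k+2$.
By Theorem \ref{thm: residue}, the invariant form $\tau=R(\lambda\wedge B\alpha)$ satisfies
\begin{equation*}
[\tau]\in F^aH^k(X)+\Fb^aH^k(X).
\end{equation*}
On the other hand $[\tau]$ lies in $W_k$ and has type $(k/2,k/2)$, where $k/2<a$.
In view of \eqref{eqn: split sum} and Lemma \ref{lem: compact support},
it remains to show that $\tau\wedge\eta\neq0$.

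We have $h\lambda=N\lambda=0$, and $e^{sN}$ is the identity in degree $2n$.
Applying $h$ to the zero form $\lambda\wedge e^{sN}\alpha\wedge\eta$ of degree $2n+1$, we get
\begin{equation*}
\lambda\wedge he^{sN}\alpha\wedge\eta=\pm\,\lambda\wedge e^{sN}\alpha\wedge h\eta
=\pm\,\lambda\wedge\alpha\wedge he^{-sN}\eta .
\end{equation*}
We integrate over $s$. Since $\eta$ is $G$-invariant, this gives
\begin{equation}\label{eqn: adjunction}
\tau\wedge\eta=\pm R(\lambda\wedge\alpha\wedge B\eta).
\end{equation}
Here $\lambda\wedge\alpha\wedge B\eta=\pm\vol_W\wedge\lambda\wedge\psi\wedge\gamma$
is a nonzero constant multiple of $t$ times the invariant volume form of $\D$.
Its image under $R$ is therefore nonzero.
\end{proof}

\subsection{Transgression on tube domains}\label{ssec: transgression}

We write $\Psi_T$ for the operator $\Psi$ of the tube domain $T=U(F)+iC(F)$ itself.
It kills products of forms of positive degree by Lemma \ref{lem: derivation}.
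Let $\mu\colon\R\times C(F)\to T$ be the map $(s,y)\mapsto(s+i)y$. Then
\begin{equation*}
\mu^{\ast}\eta=(e^{sN}\eta)|_{C(F)}+ds\wedge(he^{sN}\eta)|_{C(F)} .
\end{equation*}
So $\Psi_T(\eta)$ is the integral from $-i$ to $i$ of the coefficient of $ds$ in $\mu^{\ast}\eta$,
which is a polynomial in $s$. We need four computations, of Chern--Simons type.

\smallskip
(a) An invariant K\"ahler form on a factor of $T$ is $\sum f_{jk}\,dx_j\wedge dy_k$,
where $f$ is the logarithm of a homogeneous function on the corresponding factor of the cone.
Its image under $\Psi_T$ is $-2i\,df$.

\smallskip
(b) Let $C(F)$ consist of the positive Hermitian matrices of size $r$
over $\R$, $\C$ or the quaternions.
We write them as complex matrices $Y$ and put $w=Y^{-1}dY$.
The standard bundle $\mathcal{E}_T$ has curvature proportional to
$Y^{-1}dZ\wedge Y^{-1}dZ^{\ast}$, whose pullback by $\mu$ is
$(1+s^2)w^2-2i\,ds\wedge w$. Since $\int_{-i}^i(1+s^2)^{j-1}ds\neq0$,
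both $\Psi_T(\ch_j(\mathcal{E}_T))$ and $\Psi_T(c_j(\mathcal{E}_T))$
are nonzero multiples of $\tr w^{2j-1}$.
For $j\geq2$ this form comes from $C(F)/\R_{>0}$.
The form $\tr w^3$ is nonzero in the complex case with $r\geq2$.
The form $\tr w^5$ is nonzero in the real case with $r\geq3$
and in the quaternionic case with $r\geq2$.
Indeed, for the smallest $r$ these are the volume forms of $C(F)/\R_{>0}$.

\smallskip
(c) Let $C(F)$ be the Lorentz cone of dimension $2m\geq4$.
The tangent space of $T$ is $\R^2\otimes\R^{2m}$, with coframe $(\phi_j,\phi'_j)$.
The standard orthogonal bundle of rank $2m$ has curvature
$\Theta_{jk}=-\phi_j\wedge\phi_k-\phi'_j\wedge\phi'_k$.
The invariant forms are generated by the K\"ahler form $\omega$
and the Euler form $e={\rm Pf}(\Theta/2\pi)$, and $e\wedge\omega=0$.
Let $w_1=d\log\|y\|$, and let $w_2,\dots,w_{2m}$ be an orthonormal coframe on
$\mathbb{H}^{2m-1}=C(F)/\R_{>0}$.
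Then $\mu^{\ast}$ sends $(\phi_1,\phi'_1)$ to $(w_1,-sw_1-ds)$,
and $(\phi_j,\phi'_j)$ to $(sw_j,w_j)$ for $j>1$. Hence
\begin{equation*}
\mu^{\ast}\Theta_{1j}=ds\wedge w_j,\qquad
\mu^{\ast}\Theta_{jk}=-(1+s^2)\,w_j\wedge w_k\qquad(j,k>1),
\end{equation*}
and therefore
\begin{equation}\label{eqn: Euler}
\Psi_T(e)=\pm\frac{(2m-1)!!}{(2\pi)^m}\int_{-i}^i(1+s^2)^{m-1}ds\cdot\vol_{\mathbb{H}}
=\pm\frac{2i}{\vol(S^{2m-1})}\vol_{\mathbb{H}} .
\end{equation}

\smallskip
(d) Let $\D$ be the exceptional domain of type V or VI,
and let $C(F)$ be its Lorentz cone, of dimension $2m=8$ or $10$ respectively.
Let $c$ be the Chern character form $\ch_m$ of the tangent bundle of $\D$.
On $T$, this bundle is the sum of the tangent bundle of $T$, a trivial bundle,
and one half-spin bundle twisted by a line bundle.
The forms $\ch_m$ of the two half-spin bundles differ by $\pm e$,
and the Pontryagin forms are multiples of powers of $\omega$.
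Hence $c|_T\equiv\pm e/2$ modulo $\omega^m$,
and $\Psi_T(c|_T)$ is a nonzero multiple of $\vol_{\mathbb{H}}$.

\subsection{Proof of Theorem \ref{thm: nonsplit}}\label{ssec: proof nonsplit}

We construct $\eta$ as in Proposition \ref{prop: criterion}.
Let $F_1\succ F_2\succ\cdots$ be a maximal flag of cusps,
and let $F$ be the first one whose cone is not a Lorentz cone of odd dimension.
Every cusp is conjugate under $G$ to a subdomain of $F_1$.
So $\eta$ restricts to zero on all cusps as soon as $\eta|_{F_1}=0$.

\textit{Case 1: $F=F_1$.}
There is a form $c\in\TT$ with $\lambda\wedge\Psi_T(c|_T)\neq0$.
If $\D$ is reducible, each factor contributes a nontrivial factor to $C(F)$,
and by (a) we can take the K\"ahler form of one factor.
If $\D$ is irreducible, we use (b), (c) or (d).
In type VI with $C(F)$ of rank $3$, the form $c$ of (d) still works,
as we see by restricting to a Lorentz subcone of dimension $10$.

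Let $j\geq0$ be maximal with $(c|_F)^j\neq0$, and put $\eta=c^{j+1}$. Then $\eta|_F=0$.
By Lemma \ref{lem: derivation}, the component of $\Psi_F(\eta)$ of highest degree along $C(F)$ is
$(j+1)\,\Psi_T(c|_T)\wedge(c|_F)^j$. Its product with $\lambda$ is nonzero.

\textit{Case 2: $F\neq F_1$.}
Then $\D$ is irreducible. The cone $C(F_1)$ has rank $1$,
or else $\D$ is of type III and $C(F_1)$ has rank $2$.
The rank of $C(F_i)$ is $i$ times that of $C(F_1)$,
because the rational Weyl group permutes the corresponding blocks
of strongly orthogonal roots (\cite[\S 2.9]{BB}).

For types ${\rm I}_{p,q}$ ($2\leq p\leq q$), ${\rm II}_m$ ($m\geq5$) and ${\rm III}_g$,
let $\mathcal{E}$ be the standard bundle of rank $p$, $m$, $g$ respectively.
On $T\times F$ it is $\mathcal{E}_T\oplus\mathcal{E}_F$, so
\begin{equation*}
\Psi_F(c_j(\mathcal{E}))=\sum_i\Psi_T(c_i(\mathcal{E}_T))\wedge c_{j-i}(\mathcal{E}_F).
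\end{equation*}
We choose $\eta$ as in the following table.
The second column gives the ranks of $C(F_1)$ and $C(F)$.
The last column gives, up to a nonzero constant, one component of $\Psi_F(\eta)$.
\begin{equation*}
\begin{array}{l|c|l|l}
\D & \text{ranks} & \eta & \text{component}\\ \hline
{\rm I}_{p,q} & 1,2 & c_p(\mathcal{E}) & \tr w^3\wedge c_{p-2}(\mathcal{E}_F)\\
{\rm II}_m & 1,2 & c_{m-2}(\mathcal{E}) & \tr w^5\wedge c_{m-5}(\mathcal{E}_F)\\
{\rm III}_g & 1,3 & c_g(\mathcal{E}) & \tr w^5\wedge c_{g-3}(\mathcal{E}_F)\\
{\rm III}_g & 2,4 & c_{g-1}(\mathcal{E}) & \tr w^5\wedge c_{g-4}(\mathcal{E}_F)\\
{\rm IV}_{2m} & 1,2 & e & \vol_{\mathbb{H}}\\
{\rm V} & 1,2 & c-\kappa\omega^4 & \vol_{\mathbb{H}}\\
{\rm VI} & 1,2 & (c-\kappa\omega^5)\wedge\omega & \vol_{\mathbb{H}}\wedge\omega|_F
\end{array}
\end{equation*}
In types I and III, we have $\eta|_{F_1}=0$
because the index of the Chern form exceeds the rank of $\mathcal{E}_{F_1}$.
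The last column is nonzero, since the top Chern class of the tautological bundle
on a Grassmannian or a Lagrangian Grassmannian is nonzero.
In type II, the cusps $F_1$ and $F$ have types ${\rm II}_{m-2}$ and ${\rm II}_{m-4}$,
and we use that $c_r=0$ and $c_{r-1}\neq0$ on ${\rm SO}(2r)/{\rm U}(r)$.
In type IV, $F_1$ is a disc.
In type V, $F_1$ is a ball, and we choose the constant $\kappa$ so that $\eta|_{F_1}=0$.
In type VI, $F_1$ has type ${\rm IV}_{10}$ and $F$ is a disc.
We choose $\kappa$ so that $(c-\kappa\omega^5)|_{F_1}$ is a multiple of the Euler form,
which is killed by $\omega$.

In all cases Proposition \ref{prop: criterion} applies,
and Theorem \ref{thm: nonsplit} is proved. \qed

\section{Splitting}\label{sec: split}

In this section we prove the converse.

\begin{theorem}\label{thm: split}
If every $C(F)$ is a Lorentz cone of odd dimension, then $H^{\ast}(X)$ is split.
\end{theorem}

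The hypothesis implies that $\D$ is irreducible.
Lorentz cones of odd dimension $\geq3$ occur only for types III and ${\rm IV}_n$ with $n$ odd,
and ${\rm III}_2={\rm IV}_3$.
A $\Q$-form of ${\rm Sp}(2g,\R)$ is either split, with cones of ranks $1,\dots,g$,
or quaternionic, with cones of ranks $2,4,\dots,2[g/2]$.
This gives the list (A), (B), (C) of \S \ref{sec: intro}.

In case (A) the toroidal boundary divisor is smooth,
so $H^k(X)$ has only the weights $k$, $k+1$ and is split.
In the other cases we may pass to a finite cover of $X$,
and so take $\mathbb{G}$ simply connected.
We treat $\Q$-rank one in \S \ref{ssec: parity},
and $\Q$-rank two in \S \ref{ssec: blocks} and \S \ref{ssec: proof split}.

\subsection{Parity}\label{ssec: parity}

An irreducible unitary representation with the infinitesimal character of a
finite-dimensional representation is a Vogan--Zuckerman module,
attached to a Levi subgroup $L'$ stable under the Cartan involution (\cite{SR}).
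Its cohomology is that of the compact dual of $L'$,
shifted so as to be symmetric about the middle degree.
Its Langlands exponent is the half-sum of the positive restricted roots of $L'$
(\cite[Theorems 5.5 and 6.16]{VZ}).

Let $G={\rm Spin}(2,n)$ with $n$ odd.
The trivial infinitesimal character is $\rho_G=(\frac n2,\dots,\frac32,\frac12)$.
Let $P$ be the stabilizer of a $0$-dimensional cusp $F$,
so that $M$ is locally ${\rm SO}(1,n-1)$.
We fix an entry $\nu_1$ of $\rho_G$ and put $u=\frac n2+\nu_1$.

\begin{lemma}\label{lem: VZ}
Let $\sigma$ be an irreducible unitary representation of $M$
whose infinitesimal character is $\rho_G$ with $\nu_1$ deleted.

(1) There is an integer $0\leq j\leq\nu_1-\frac12$ such that $\sigma$ is in the discrete series
if $j=0$, and has Langlands exponent $j-\frac12$ if $j>0$.
Its cohomology with coefficients in $\wedge^uU(F)^{\ast}$ lies in the degrees $\frac{n-1}2\pm j$.

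(2) If $\Ind_P(\sigma,\nu_1)$ has an irreducible unitary quotient $J$, then $j=\nu_1-\frac12$.
The space $H^{\ast}(J)$ has a basis $\eta,\ \omega\wedge\eta,\dots,\ \omega^{2\nu_1}\wedge\eta$,
of types $(n-u,n-u),\dots,(u,u)$.
\end{lemma}

\begin{proof}
(1) The noncompact factor of $L'$ is ${\rm SO}(1,2j)$.
The infinitesimal character then contains $\frac12,\dots,j-\frac12$, so $j-\frac12<\nu_1$.

(2) By induction in stages, the Langlands exponent of $J$ is
$(\nu_1,0)$ if $j=0$, and $(\nu_1,j-\frac12)$ otherwise.
The noncompact factor of $L'$ is now ${\rm U}(1,c)$ or ${\rm SO}(2,2j'+1)$.
The first has an exponent with two equal entries, so it is excluded.
The second has exponent $(\frac12,0)$ if $j'=0$, and $(j'+\frac12,j'-\frac12)$ otherwise.
So $j=j'=\nu_1-\frac12$, and the compact dual is a quadric of odd dimension $2\nu_1$.
\end{proof}

Consider case (B) in $\Q$-rank one.
Let $\alpha\in\HH^k_+$ have coefficients in $\Ind_P(\sigma,\nu_1)$,
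so that $k=u+\frac{n-1}2\pm j$.
If $R$ is nonzero on this module, then $k=n$ or $k=2u-1$ by Lemma \ref{lem: VZ}.
Thus $k$ is odd, while $J$ has cohomology only in even degrees.
Hence $R(\lambda\wedge B\alpha)=0$, and $H^k(X)$ is split by Theorem \ref{thm: rank one}.

Case (C) is similar. Here $M$ is locally ${\rm SL}(2,\R)^2$,
with one factor acting on $C(F)$ and the other on $F$.
Kostant's constituents are indexed by $x=(x_1,x_2,x_3)$ with
$x_1>x_2$, $x_3>0$ and $\{|x_1|,|x_2|,x_3\}=\{1,2,3\}$.
The one indexed by $x$ is generated by the wedge product of the roots of $\w$ positive on $x$.
Let $\alpha\in\HH^k$ belong to $x$ and to an irreducible representation
$\sigma\boxtimes\sigma'$ of $M$.
Either $\sigma$ is in the discrete series and $\alpha$ has degree $1$ in $dy$,
or $\sigma$ is one-dimensional, $x_1-x_2=1$, and this degree is even.
The same holds for $\sigma'$, with $x_3$ and the degree along $F$.

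The number $a+b-k$ is the degree in $\theta$ minus the degree in $dy$.
So $a+b\geq k+2$ forces $x_2>0$.
The Langlands exponent of a unitary quotient $J$ then begins with $(x_1,x_2)$
if $\sigma$ is one-dimensional, and with two entries $(x_1+x_2)/2\geq\frac32$ otherwise.
Its last entry is $1$ if $\sigma'$ is one-dimensional, and $0$ otherwise.
The only exponents of Vogan--Zuckerman modules of ${\rm Sp}(6,\R)$ with an entry $>1$ are
$(3,2,1)$ and $(2,1,0)$.
In the first case $J$ is trivial and $k\equiv7\pmod2$.
In the second case $L'={\rm Sp}(4,\R)\times{\rm U}(1)$,
so $J$ has cohomology in the degrees $3,5,7,9$,
whereas $x=(2,1,3)$ and $k\equiv5+1\pmod2$.
In both cases $H^k(J)=0$, and Theorem \ref{thm: rank one} applies again.

\subsection{Franke's filtration}\label{ssec: blocks}

It remains to treat $\mathbb{G}={\rm Spin}(2,n)$ of Witt index $2$, with $n$ odd.
Then $\G$ is a congruence subgroup (\cite{Kn}).
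Let $P$ and $Q$ be the stabilizers of adjacent cusps of dimensions $0$ and $1$,
and put $P_0=P\cap Q$. Restriction to the $0$-dimensional cusps
\begin{equation}\label{eqn: restriction}
H^k(X)\to\bigoplus_F H^k(\G(F)\backslash\D)
=\bigoplus_F\bigoplus_vH^{k-v}(\G_M,\wedge^vU(F)^{\ast})
\end{equation}
is a morphism of mixed Hodge structures,
where the $v$-th summand has type $(v,v)$ (\cite{HZ2}, \cite{BW}).

\begin{lemma}\label{lem: weights}
The kernel of \eqref{eqn: restriction} lies in $W_{k+1}$.
\end{lemma}

\begin{proof}
Remove from $X^{\Sigma}$ the fibers over the $0$-dimensional cusps.
We obtain a smooth variety $X'$ in which $D'=X'-X$ is a smooth divisor.
The kernel is the image of $H^k_c(X',Rj_{\ast}\Q)$, where $j\colon X\to X'$.
This group lies in an exact sequence between $H^k_c(X')$ and $H_c^{k-1}(D')(-1)$,
so its weights are $\leq k+1$.
\end{proof}

In particular, only types $(v,v)$ occur in weights $\geq k+2$.

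\begin{lemma}\label{lem: acyclic}
Let $\Pi$ be induced from $P$ with generalized exponent $\nu_1$,
and put $u=\frac n2+\nu_1$.
Then $\Omega^{\bullet}(\Pi)$ is the direct sum of its subcomplexes of degree $v$ in $\theta$,
and those with $v\neq u$ are acyclic.
Hence $\Omega^{\bullet}(\Pi)/F^u$ and $\Omega^{\bullet}(\Pi)/\Fb^u$ are acyclic.
\end{lemma}

\begin{proof}
Here $\theta=dx$ is closed.
The Lie derivative along $\sum y_j\,\partial/\partial y_j$ is homotopic to zero
on the $v$-th subcomplex, and acts on it with generalized eigenvalue $u-v$.
The last assertion follows by applying $e^{\pm iN}$ (Lemma \ref{lem: shear}).
\end{proof}

By Franke \cite{Fr1} we have $H^k(X)=H^k(\mathcal{A})$, where $\mathcal{A}$ is the space of
automorphic forms with generalized infinitesimal character $\rho_G$.
We decompose $\mathcal{A}$ by cuspidal support (\cite{FS}).
The summands supported on $G$ or $Q$ have zero constant term along $P$.
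So they contribute to $W_{k+1}$ by Lemma \ref{lem: weights}.

Let $\NN$ be any other summand.
It is supported either on $P$ with exponent $\nu_1$, or on $P_0$ with exponent $(\nu_1,\nu_2)$,
where $\nu_1>\nu_2$ are entries of $\rho_G$. Put $u=\frac n2+\nu_1$.
The exponents of $\NN$ along $P$ are $\leq\nu_1$.
By the two lemmas and the strictness of \eqref{eqn: restriction},
$H^k(\NN)$ lies in $W_{\max(2u,k+1)}$.
By Lemma \ref{lem: criterion}, it is therefore enough to prove
\begin{equation}\label{eqn: goal}
H^k(\NN)\subset W_{k+1}+F^u\cap\Fb^u\qquad\text{for } k\leq2u-2 .
\end{equation}

Franke's filtration (\cite[Theorem 14]{Fr1}) gives submodules
$\NN_G\subset\NN_Q\subset\NN$ as follows.
\begin{itemize}
\item $\NN_G$ consists of the square-integrable forms.
\item $\NN_Q/\NN_G\simeq\Pi_Q:=I_Q\otimes\C[\log t]$, through the Laurent coefficients of
Eisenstein series. Here $I_Q$ is induced from the residual forms on the Levi subgroup of $Q$
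with the given support. These are invariant under ${\rm SL}(2,\R)$, and $I_Q=0$
unless the support is $P_0$ and $\nu_1-\nu_2=1$.
\item $\NN/\NN_Q$ is filtered by modules $\Ind_P(\sigma,\nu_1)\otimes\C[\log t]$
with $\sigma$ unitary and, if the support is $P_0$,
by the module induced from $P_0$ with exponent $(\nu_1,\nu_2)$ and all powers of the two logarithms.
\end{itemize}
No quotient is induced from $P$ with exponent $\nu_2$,
since by Lemma \ref{lem: VZ} (1) the corresponding $\sigma$ cannot have exponent $\nu_1$.
The exponents $(\nu_1,0)$ and $(\nu_1-\frac12,\nu_1-\frac12)$ are incomparable,
which allows us to put the piece from $Q$ before the piece from $P$.

\begin{lemma}\label{lem: residual}
The module $\NN_G$ is a quotient of a sum of the above modules $\Ind_P(\sigma,\nu_1)$.
If the support is $P_0$, the Eisenstein series attached to $I_Q$ have at most simple poles,
and their residues give a surjection $R\colon I_Q\to\NN_G$.
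\end{lemma}

\begin{proof}
If the support is $P$, then $\NN_G$ is the space of residues at $\nu_1$.
Let the support be $P_0$, with Eisenstein series $E(f,x)$, $x=(x_1,x_2)$.
Its singularities near $(\nu_1,\nu_2)$ come from the intertwining operators of rank one
for the roots $x_1\pm x_2$, $x_1$, $x_2$.
A pole of such an operator at a positive point is simple,
and produces a residual representation of a Levi subgroup.
This is impossible for $x_1+x_2$ because $\nu_1+\nu_2>1$,
and for $x_1$ by Lemma \ref{lem: VZ} (1). So $s_1s_2E(f,x)$ is holomorphic, where
\begin{equation*}
s_1=(x_1-x_2)-(\nu_1-\nu_2),\qquad s_2=x_2-\nu_2 .
\end{equation*}

By \cite[Theorem 1.4]{FS}, every $\phi\in\NN$ is the coefficient of $(s_1s_2)^{-1}$ in
$E(g(s_1,s_2),x)$ for a Laurent polynomial $g$ with values in the inducing space.
Suppose that $\phi$ is square-integrable. Then the exponents
$(\nu_1,\nu_2)$, $(\nu_2,\nu_1)$ and $(\nu_1,-\nu_2)$ are absent from its constant term.
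The absence of the first means that no monomial of $g$ has negative degree in both variables.
Let $g_1$ be the part of $g$ of negative degree in $s_2$.
The absence of the second means that $g_1(0,s_2)$ is killed by the residue
of the intertwining operator for $x_1-x_2$.
Then $E(g_1,x)$ has no pole along $s_1=0$, so $g_1$ does not contribute to $\phi$.
In the same way, the third exponent disposes of the part of negative degree in $s_1$.

Thus $\NN_G$ consists of the values of $s_1s_2E(f,x)$ at $s_1=s_2=0$.
We obtain the two assertions by taking the two residues in either order.
\end{proof}

\subsection{Proof of \eqref{eqn: goal}}\label{ssec: proof split}

By Lemma \ref{lem: acyclic}, the map
\begin{equation}\label{eqn: qis}
\Omega^{\bullet}(\NN_Q)/F^u\to\Omega^{\bullet}(\NN)/F^u
\end{equation}
is a quasi-isomorphism, and similarly for $\Fb^u$.
If $\NN_Q=0$, this gives $H^k(\NN)\subset F^u\cap\Fb^u$.
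So we assume $\NN_Q\neq0$.
By Lemma \ref{lem: VZ} and Lemma \ref{lem: residual},
every $\sigma$ that occurs then has $j=\nu_1-\frac12$,
and $\nu_2=\nu_1-1$ if the support is $P_0$.
The pieces from $P$ have cohomology in the degrees $n$ and $2u-1$.
By Kostant's theorem, the piece from $P_0$ has cohomology in the degree
$n-1+\nu_1+\nu_2=2u-2$ only.

Next we describe $\Omega^{\bullet}(\Pi_Q)$.
Let now $F$ be a $1$-dimensional cusp, so that $\w$ is a Heisenberg algebra of dimension $2n-3$.
As a complex of $L$-modules, $\wedge^{\bullet}\w^{\ast}$ is the sum of
its cohomology and a contractible complex.
Constituents of $H^{\ast}(\w)$ whose $A$-weight does not match the exponent of $I_Q$
contribute complexes which are contracted by means of $y\,\partial/\partial y$.
All these contractions preserve limit types.
Of the other constituents, only one matches the representation of ${\rm Spin}(n-2)$
in the inducing datum.
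It has degree $2u-3$, contains $\theta$, and is invariant under ${\rm SL}(2,\R)$.
So its limit type is $(u-1,u-1)$.
It follows that $(\Omega^{\bullet}(\Pi_Q),F_{\infty})$ is filtered quasi-isomorphic to
\begin{equation}\label{eqn: Q piece}
V\oplus(V\wedge\omega_F),
\end{equation}
where $V\subset\Omega^{2u-3}(I_Q)$ consists of closed forms of limit type $(u-1,u-1)$
and $\omega_F$ is the K\"ahler form of $F$.
The cohomology of $I_Q$ is the sum of \eqref{eqn: Q piece} and its product with $\lambda$.

By Lemma \ref{lem: shear}, the complex $F^u\Omega^{\bullet}(\Pi_Q)$ has cohomology
only in degree $2u-1$, where it equals $H^{2u-1}(\Pi_Q)$.
By Lemma \ref{lem: VZ}, $F^u\Omega^{\bullet}(\NN_G)$ lies in degree $2u$.
Hence $H^i(F^u\Omega^{\bullet}(\NN_Q))\to H^i(\NN_Q)$ is injective for $i\leq2u-1$.
So $H^k(\NN_Q)$ surjects onto $H^k(\Omega^{\bullet}(\NN_Q)/F^u)$ for $k\leq2u-2$.
Let $Y$ be the image of $H^k(\NN_Q)$ in $H^k(\NN)$.
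By \eqref{eqn: qis}, for every $x\in H^k(\NN)$ there are
\begin{equation}\label{eqn: lifts}
x_+\in F^u,\quad x_-\in\Fb^u\qquad\text{with}\qquad x\equiv x_+\equiv x_-\pmod Y .
\end{equation}

We have $Y\subset W_{k+1}$.
Indeed, for even $k$ the space $Y$ comes from $\NN_G$.
For odd $k$, the group $H^k(\NN_Q)$ injects into $H^k(\Pi_Q)$, so it vanishes unless $k=2u-3$.
In that case we use that the exponents of $\NN_Q$ along $P$ are $\leq\nu_1-1$,
whence $Y\subset W_{2u-2}=W_{k+1}$.

So \eqref{eqn: goal} holds if $H^k(\NN/\NN_Q)=0$, and it holds if $Y=0$ by \eqref{eqn: lifts}.
Two cases are left, both with support $P_0$.

\textit{The case $k=2u-2$.}
We show that $Y=0$ (compare \cite{RS}).
The inducing representation of ${\rm Spin}(n-2)$ has highest weight
$(2,\dots,2,0,\dots,0)$ with $n-u$ entries $2$, and it occurs in every $K$-type of $I_Q$.
The weights of $\mathfrak{p}$ for this group are $0$ and $\pm e_j$.
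So it does not occur in $\wedge^i\mathfrak{p}\simeq\wedge^{2n-i}\mathfrak{p}$ for $i<2(n-u)$.
Hence $\Omega^{2u+1}(I_Q)=0$, and $R$ maps
$H^{2u}(I_Q)=\lambda\wedge V\wedge\omega_F$ onto $H^{2u}(\NN_G)$.
The K\"ahler form $\omega$ of $\D$ differs from a nonzero multiple of $\omega_F$
by a multiple of $d(\theta/y)$, and $\theta/y$ is $Q$-invariant. Therefore
\begin{equation*}
H^{2u}(\NN_G)=\omega\wedge R(\lambda\wedge V).
\end{equation*}
By Lemma \ref{lem: VZ}, multiplication by $\omega$ is injective on $H^{2u-2}(\NN_G)$.
So $H^{2u-2}(\NN_G)=R(\lambda\wedge V)$.
These forms are exact by \eqref{eqn: d Eisenstein},
which is valid for $I_Q$ by Lemma \ref{lem: residual}.

\textit{The case $k=n=2u-3$.}
We show that $x_+=x_-$.
Restrict to the link $(\G\cap W(F))\backslash W(F)$ of a point of a $1$-dimensional cusp.
This is a circle bundle over an abelian variety of dimension $n-2$,
and its cohomology $H^k(\w)$ is pure of weight $k+1$.
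The image of $H^k(X)$ is invariant under monodromy, hence under ${\rm SL}(2,\R)$,
so it has type $(u-1,u-1)$.
Thus $x_+-x_-\in F^u+\Fb^u$ restricts to zero on all these links.
On the other hand, $x_+-x_-$ comes from a class in $H^k(\NN_Q)\subset H^k(\Pi_Q)=V$.
Its image in $V$ is the component of these restrictions with the $A$-weight of $I_Q$,
so it is zero.

This proves \eqref{eqn: goal}, and the proof of Theorem \ref{thm: split} is finished. \qed

\section{Non-neat case}\label{sec: non-neat}

Now let $\G$ be an arbitrary arithmetic subgroup of $G$.

\begin{proposition}
Theorem \ref{thm: intro main} and Proposition \ref{prop: criterion}
hold without the assumption that $\G$ is neat.
\end{proposition}

\begin{proof}
Take a neat normal subgroup $\G'$ of finite index and put $X'=\G'\backslash\D$.
Then $H^k(X)$ is the mixed Hodge substructure $H^k(X')^{\G/\G'}$.
If $H^k(X')$ is split, so is $H^k(X)$.
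In the situation of Proposition \ref{prop: criterion},
the nonzero class $[\tau]=[E_-]-[E_+]$ on $X'$ is invariant under $\G/\G'$.
Averaging, we see that it lies in $F^aH^k(X)+\Fb^aH^k(X)$.
So $H^k(X)$ is not split.
\end{proof}

\section{Examples}\label{sec: example}

We conclude by writing out the results in the classical cases.

\subsection{Hilbert modular varieties}

Here $C(F)=\R_{>0}^n$. For $n\geq2$ we take for $\eta$ the K\"ahler form of one factor,
and find that $H^{2n-2}(X)$ is not split.
By (a) of \S \ref{ssec: transgression}, the extension class involves
the periods of the forms $d\log y_j$, that is, logarithms of units.
This agrees with \cite{Cas}, \cite{DS}, \cite{Si},
where the rational extension classes are also determined.

\subsection{Siegel modular varieties}

Let $\G<{\rm Sp}(2g,\Q)$ be any arithmetic subgroup.
For $g\leq2$ the cohomology is split in all degrees.
For $g\geq3$ we take $\eta=c_g(\mathcal{E})$, and find that $H^{g(g-1)}(X)$ is not split.
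For $\G={\rm Sp}(6,\Z)$ this is the extension of \cite{Hai}, \cite{Lo2}.

\subsection{Orthogonal modular varieties}\label{ssec: orthogonal}

Let $X$ be attached to a rational quadratic form of signature $(2,n)$.
For odd $n$ the cohomology is split.
Let $n=2m\geq4$ and let $\G$ be neat. We prove Corollary \ref{cor: intro}.

Let $F$ be a $0$-dimensional cusp, $\G_F$ the image of $\G(F)$ in ${\rm GL}(U(F))$,
and $z_1,\dots,z_n$ the coordinates given by a basis of $U(F)\cap\G$.
The form $\alpha=dx_1\wedge\cdots\wedge dx_n$ has limit type $(n,n)$,
and $\alpha_+=dz_1\wedge\cdots\wedge dz_n$.
By Theorem \ref{thm: residue}, $E=E_+$ is a closed $(n,0)$-form, hence holomorphic.
This is the Eisenstein series of canonical weight defined by Hecke summation.
Since $E_-=\bar E$, we have $2i\,{\rm Im}[E]=-[\tau]$ with $\tau=R(\lambda\wedge B\alpha)$.

The invariant $n$-forms are spanned by $\omega^m$ and $e$.
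Since $\Psi_F(\omega^m)=0$, \eqref{eqn: adjunction} gives $\tau\wedge\omega^m=0$,
so $\tau$ is a multiple of $e$.
For $\varphi\in\Omega^{2n-1}(I(\C,\rho))$, the classical formula for the constant residue
(the method of \cite{La1}) reads
\begin{equation*}
\int_XR(\lambda\wedge\varphi)=\pm\int_{\G(F)\backslash\{t=1\}}\varphi .
\end{equation*}
Together with \eqref{eqn: adjunction} and \eqref{eqn: Euler}, it gives
\begin{equation*}
\int_X\tau\wedge e=\pm2i\,\frac{\vol(\G_F\backslash\mathbb{H}^{n-1})}{\vol(S^{n-1})}.
\end{equation*}
On the quadric of dimension $n$, the class $e^2$ has degree $\pm2$
and the Euler number is $n+2$.
Hence $\int_Xe^2=\pm2\chi(X)/(n+2)$ by Harder's Gauss--Bonnet formula \cite{Ha1}.
Finally $[e]\neq0$ by Lemma \ref{lem: compact support}.
This proves Corollary \ref{cor: intro}.

In particular, no nonzero multiple of $E$ has real periods.
Otherwise $[\bar E]$, and hence $[e]$, would lie in $F^n$.

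\subsection{Unitary modular varieties}

Consider a Hermitian form of signature $(p,q)$, $1\leq p\leq q$,
over an imaginary quadratic field.
For $p=1$ we are in case (A).
For $p\geq2$ we take $\eta=c_p(\mathcal{E})$, and find that $H^{2p(q-1)}(X)$ is not split.
For an isotropic Hermitian form over a CM field of degree $>2$,
the domain is reducible, so the cohomology is never split.

\end{document}
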